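\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cm}{\mathcal M}
\newcommand{\cj}{\mathcal J}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newenvironment{claim}[1]{\par\bigskip\noindent{\bf #1.}\ \it}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\it #1.}\ }{\hfill$\Box$\par\medskip}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf On the complemented subspaces of C*-algebras\\[3pt] and the Banach space of the Fermion algebra}

\vspace{.3in}
{\bf ABSTRACT}
\end{center}

A complemented subspace of a separable nuclear C*-algebra is shown to be isomorphic to the Fermion algebra precisely when its dual contains the predual of a von Neumann algebra which is not of Type I. This is a noncommutative counterpart of Rosenthal's theorem on the complemented subspaces of $C[0,1]$, and it extends the isomorphism theorems of Arazy, Power and Kirchberg from algebras to all their complemented subspaces. It is deduced from a factorisation theorem for operators on arbitrary C*-algebras. For completely complemented subspaces, Banach space isomorphism with the Fermion algebra is shown to imply complete isomorphism.

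\vspace{.3in}

The Fermion algebra $F$ is the infinite tensor product of copies of $M_2$. As a Banach space it plays the part among nuclear C*-algebras that $C[0,1]$ plays among commutative ones. Arazy \cite{ara} identified every infinite-dimensional matroid algebra other than the compact operators with this space, Power \cite{pow} did the same for the AF algebras which are not of Type I, and Kirchberg \cite{kir} for all the separable nuclear C*-algebras which are not of Type I. These are analogues of Milutin's theorem. In each case a copy of $F$ is found by using the multiplication, through a Bratteli diagram or through Glimm's theorem \cite{gli}. Haagerup, Rosenthal and Sukochev \cite{hrs} showed that the Type I distinction can also be seen in the Banach space structure of preduals. See \cite{ros2} for a survey.

In the commutative theory there is a deeper result, in which the space need not be an algebra at all. Rosenthal \cite{ros} proved that an operator on $C[0,1]$ whose adjoint has nonseparable range preserves a copy of $C[0,1]$, and that a complemented subspace with nonseparable dual is isomorphic to the whole space. We obtain the corresponding theorem for $F$. If $T$ is a bounded operator from any C*-algebra to a separable Banach space, then the identity of $F$ factors through $T$ if and only if $T^*$ preserves a copy of the predual of some von Neumann algebra which is not of Type I (Theorem 2.1). It follows that a complemented subspace $X$ of a separable nuclear C*-algebra is isomorphic to $F$ as soon as $X^*$ contains such a predual (Theorem 2.2). In particular $F$ is determined among these spaces by its dual.

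No positivity or complete boundedness is assumed in these results, and the copy of the predual need not be complemented or weak* closed. When the projection onto $X$ is completely bounded, the same Banach space hypothesis forces $X$ to be completely isomorphic to $F$ (Theorem 2.3). We also find that a separable Banach space has $F$ as a quotient if and only if its dual contains the predual of the hyperfinite II$_1$ factor. The model for this is the theorem of Pe\l czy\'nski \cite{pel} and Hagler \cite{hag} on duals containing $L^1$.

The main step is to show that the identity of $F$ factors through every bounded surjection from a C*-algebra onto $F$. On a suitable corner the surjection is almost positive. From arbitrary bounded lifts of a basis of unitaries we then build, by a quadratic formula, a completely positive map into the bidual which retains a fixed part of the lifting property. A theorem of Lusin type brings this map back into the algebra. The result is an operator on $F$ with nonzero diagonal, and this is inverted on a randomly chosen subsystem by means of embeddings of the compression type used in \cite{pow}. The diagonal is an analogue of the atomic part in Kalton's representation of operators on $L^1$ \cite{kal}, and the passage to a subsystem is in the tradition of Blower's work on $B(\ell^2)$ \cite{blo}.

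\section{Surjections onto the Fermion algebra}

Spaces are complex, and an operator is a bounded linear map. We say that the identity of $F$ {\em factors through} $T:Y\to X$ if $qTj=\id$ for some operators $j:F\to Y$ and $q:X\to F$.

Realise $F$ as $\bigotimes_{k\ge1}M_{n_k}$ with $n_k=2^k$. Put $H_m=\C^{n_1}\ot\dots\ot\C^{n_m}$ and $F_m=B(H_m)$, with $F_0=\C$. Then $F=F_m\ot F^m$, where the tail algebra $F^m$ is isomorphic to $F$. Write $\tau$ for the tracial state and $\gamma$ for the transposition of $F$. Let $\Omega$ be the product of the unit spheres of the spaces $\C^{n_k}$, with the product $\mu$ of the uniform probability measures. A point $x=(x_k)$ of $\Omega$ determines a pure product state $\omega_x$ and a decreasing sequence of projections $e_m(x)\in F_m$, where $e_m(x)$ has range spanned by $x_1\ot\dots\ot x_m$. Define the {\em diagonal} of an operator $V:F\to F$ to be
\[
\lambda(V)=\int_\Omega\ \lim_m\ \omega_x(V(e_m(x)))\,d\mu(x).
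\]
The limit exists because $\omega_xV$ is a linear combination of positive functionals.

\begin{claim}{Lemma 1.1}
If $\lambda(V)\ne0$ then there are completely positive contractions $j,q:F\to F$ such that $qVj$ is a complete isomorphism of $F$ onto $F$.
\end{claim}

\begin{pf}
Assume that $\|V\|\le1$. Let $v:\C^d\to H_m$ be an isometry, and for $r\ge m$ put $v[x,r]=v\ot x_{m+1}\ot\dots\ot x_r$. Let $\kappa_v:F\to M_d\ot F^m$ be the compression $y\mapsto(v\ot1)^*y(v\ot1)$. Let $\kappa_{v,x}:F\to M_d$ be $\kappa_v$ followed by the slice map of $\omega_x|F^m$. For each $y\in F$,
\begin{equation}\label{freeze}
\|\kappa_{v[x,s]}(y)-\kappa_{v,x}(y)\ot1\|\to0\qquad(s\to\infty),
\end{equation}
since the difference vanishes for $y\in F_s$. Define contractions on $M_d$ by
\[
V_{v,x}(z)=\lim_r\kappa_{v,x}V\big(v[x,r]\,z\,v[x,r]^*\big),\qquad V_v=\int V_{v,x}\,d\mu(x).
\]
The limit exists as before, the argument of $V$ being decreasing in $r$ when $z\ge0$. The sequence $V_{v[x,r]}$, $r\ge m$, is the martingale of the function $x\mapsto V_{v,x}$, and so it converges to $V_{v,x}$ almost everywhere.

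Let $n=n_{m+1}$ and let $w:\C^l\to\C^n$ be a uniformly distributed isometry, where $l$ is 1 or 2. We claim that
\begin{equation}\label{conc}
\E\,\|V_{v\ot w}-V_v\ot\id_{M_l}\|_{cb}\le K_d\,n^{-1/2},
\end{equation}
with constants $K_1\le K_2\le\dots$ which do not depend on $v$ or $m$. The map $V_{v\ot w}$ is the compression by $1\ot w$ of the contraction $V_{v\ot1_n}$ on $M_d\ot M_n$, and $V_v$ is its mean when $l=1$. Taking matrix coefficients in the factor $M_d$, it is enough to consider a contraction $\Gamma$ on $M_n$ and the maps $\Gamma^w(z)=w^*\Gamma(wzw^*)w$. Write $w=gw_0$ with $g$ a Haar unitary. The mean of $y\mapsto g^*\Gamma(gyg^*)g$ is a contraction commuting with all unitary conjugations, so it has the form $y\mapsto\alpha y+\beta\Tr(y)1$. Here $|\alpha|\le1$ and $|\alpha+n\beta|\le1$, whence $|\beta|\le2/n$. Thus $\E\,\Gamma^w(z)=\alpha z+\beta\Tr(z)1$ is within $O(1/n)$ of $(\alpha+\beta)z$, and $\alpha+\beta$ is the mean for $l=1$. Finally, each coefficient of $\Gamma^w$ is a 4-Lipschitz function of $g$ for the Hilbert--Schmidt metric. By concentration of measure on $U(n)$ \cite[Chapter 5]{mec} its mean deviation is $O(n^{-1/2})$. This proves (\ref{conc}).

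Put $c_m=\sum_{k>m}n_k^{-1/2}$. Summing (\ref{conc}) along the martingale gives
\[
\int\|V_{v,x}-V_v\|_{cb}\,d\mu\le K_dc_m .
\]
Suppose that $K_dc_m<\delta$. Choose a point $x$ at which the martingale converges to $V_{v,x}$ and $\|V_{v,x}-V_v\|_{cb}<\delta$. Next choose $r$ large, and then use (\ref{freeze}). For all large $s\ge r$ the isometries $u=v[x,r]$ and $v'=v[x,s]$ satisfy
\begin{equation}\label{step}
\|V_{v'}-V_v\|_{cb}<\delta,\qquad
\|\kappa_{v'}V(u\,\cdot\,u^*)-V_v(\cdot)\ot1\|_{cb}<\delta .
\end{equation}

Fix $\delta_k>0$, for $k\ge0$, with $\sum\delta_k<|\lambda(V)|/12$. Choose $m$ with $K_1c_m<\delta_0$. The mean of the scalars $V_{x_1\ot\dots\ot x_m}$ is $\lambda(V)$, so there is a unit vector $t_0\in H_m$ for which $\lambda_0=V_{t_0}$ satisfies $|\lambda_0|\ge|\lambda(V)|$. Suppose that an isometry $t_k:\C^{2^k}\to H_m$ has been chosen, for some $m$ with $K_{2^k}c_m<\delta_k$. Apply (\ref{step}) with $v=t_k$ and $\delta=\delta_k$ to obtain $u_k=u$ and $v_k=v'$, taking $s=s_k$ so large that $K_{2^{k+1}}c_{s_k}<\delta_{k+1}$. By (\ref{conc}) there is an isometry $w:\C^2\to\C^{n_{s_k+1}}$ such that $t_{k+1}=v_k\ot w$ satisfies $\|V_{t_{k+1}}-V_{v_k}\ot\id\|_{cb}<\delta_{k+1}$. This continues the induction. Writing $\Lambda_k=V_{t_k}$ and $\Delta_k=\Lambda_k-\Lambda_{k-1}\ot\id$, we have $\|\Delta_k\|_{cb}<\delta_k+\delta_{k-1}$.

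Let $G=\bigotimes M_2$ be another copy of $F$. Let $E_k$ be the trace preserving expectation onto the product $G_k$ of the first $k$ factors, and put $D_0=E_0$ and $D_k=E_k-E_{k-1}$. The formulae $q(y)=v_k^*yv_k$, for $y\in F_{s_k}$, are consistent and define a unital completely positive map $q:F\to G$. For $z\in\bigcup G_k$ put
\[
j(z)=\sum_ku_k(D_kz)u_k^* .
\]
We have $u_{i+1}=u_i\ot w_i$ for isometries $w_i$ on $\C^2$, and so for $z\in G_k$
\[
j(z)=u_kzu_k^*+\sum_{i<k}u_iE_i(z)u_i^*\ot(1-w_iw_i^*).
\]
Thus $j$ is completely positive, with $j(1)=u_0u_0^*$, and it extends to $G$.

Now $q=(\id\ot q_k)\kappa_{v_k}$ for a unital completely positive map $q_k$ on $F^{s_k}$. By (\ref{step}) the map $S_k=qV(u_k\,\cdot\,u_k^*)-\Lambda_k$ on $G_k$ has $\|S_k\|_{cb}<\delta_k$. Since $\Lambda_k=\lambda_0\,\id+\sum_{1\le i\le k}\Delta_i\ot\id$, we obtain
\[
qVj=\lambda_0\,\id+\sum_{i\ge1}(\Delta_i\ot\id)(\id-E_{i-1})+\sum_{k\ge0}S_kD_k .
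\]
Hence $\|qVj-\lambda_0\,\id\|_{cb}\le6\sum\delta_k<|\lambda_0|/2$, and the lemma follows.
\end{pf}

The next lemma is a version, for completely positive maps, of the noncommutative Lusin theorem \cite{sai}. Functionals on $A$ are identified with normal functionals on $A^{**}$.

\begin{claim}{Lemma 1.2}
Let $\phi$ be a state of a unital C*-algebra $A$, let $\Theta:F\to A^{**}$ be a completely positive contraction and let $\eta>0$. Then there is a completely positive contraction $\Theta':F\to A$ such that
\[
\Big|\sum_i\psi_i\big(\Theta'(y_i)-\Theta(y_i)\big)\Big|\le\eta
\]
for all finite families of contractions $y_i\in F$ and positive functionals $\psi_i$ with sum $\phi$.
\end{claim}

\begin{pf}
Write $d(\Theta,\Theta')$ for the supremum of the left hand side, and put $N=A^{**}$. Recall that a completely positive map $\Phi$ from a unital C*-algebra to a von Neumann algebra can be written as $\Phi(1)^{1/2}\Lambda(\cdot)\Phi(1)^{1/2}$ with $\Lambda$ unital and completely positive \cite{ce}.

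Fix $m$ and let $e_{st}$ be the matrix units of $F_m=M_n$. The formula $\hat\Theta(y)=[\Theta(e_{st}\ot y)]$ gives a bijection between the completely positive maps $F\to N$ and the completely positive maps $F^m\to M_n(N)$. Write $\hat\Theta=B^{1/2}\Lambda(\cdot)B^{1/2}$, where $B=[\Theta(e_{st})]$ is the Choi matrix of $\Theta|F_m$. Suppose that $B_\alpha$ is a bounded net of positive matrices converging strongly to $B$, and define $\Theta_\alpha$ by $\hat\Theta_\alpha=B_\alpha^{1/2}\Lambda(\cdot)B_\alpha^{1/2}$. Then $\Theta_\alpha|F_m$ has Choi matrix $B_\alpha$, and
\begin{equation}\label{dist}
d(\Theta_\alpha,\Theta)\to0 .
\end{equation}
Indeed, $\Theta_\alpha(y)-\Theta(y)$ is a sum of a fixed number of terms $a^*z(y)b$. In each term $\|z(y)\|\le\|y\|$, the elements $a,b$ are bounded and independent of $y$, and one of them is an entry of $B_\alpha^{1/2}-B^{1/2}$. So (\ref{dist}) follows from the Cauchy--Schwarz estimate
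\[
\sum_i|\psi_i(a^*z(y_i)b)|\le\phi(a^*a)^{1/2}\phi(b^*b)^{1/2}.
\]

By (\ref{dist}) with $m=0$ and Kaplansky's theorem, an arbitrarily small change in $\Theta$ makes $\Theta(1)$ a positive contraction in $A$. Suppose now that $\Theta(F_{m-1})\subseteq A$. We show that a further arbitrarily small change, which does not alter $\Theta|F_{m-1}$, achieves $\Theta(F_m)\subseteq A$.

Write $F_{m-1}=M_p$ and $F_m=M_p\ot M_r$, so that $B\in M_p(N)\ot M_r$. The Choi matrix of $\Theta|F_{m-1}$ is $c=(\id\ot\Tr)B$, and it lies in $M_p(A)$. Normalising the completely positive map $M_r\to M_p(N)$ with Choi matrix $B$, we obtain
\[
B=(c^{1/2}\ot1)D(c^{1/2}\ot1),\qquad D\ge0,\quad(\id\ot\Tr)D=1 .
\]
Take a bounded net of positive elements $D_\alpha\in M_p(A)\ot M_r$ converging strongly to $D$. Put $t_\alpha=(\id\ot\Tr)D_\alpha$, $g_\alpha=\max(1,t_\alpha)^{-1/2}$ and
\[
D'_\alpha=(g_\alpha\ot1)D_\alpha(g_\alpha\ot1)+r^{-1}(1-g_\alpha t_\alpha g_\alpha)\ot1 .
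\]
These elements are positive, have partial trace 1 and converge strongly to $D$. The matrices $B_\alpha=(c^{1/2}\ot1)D'_\alpha(c^{1/2}\ot1)$ have entries in $A$ and partial trace $c$, so (\ref{dist}) provides the required change.

Make these changes successively, with distances summing to at most $\eta$. The maps are eventually constant on each $F_m$, and their limit is $\Theta'$.
\end{pf}

Call a contraction $Q:A\to F$ {\em $\eps$-positive} if, for every state $\omega$ of $F$, the functional $\omega Q$ is within distance $\eps$ of a state of $A$.

\begin{claim}{Lemma 1.3}
Let $A$ be a unital C*-algebra, let $Q:A\to F$ have norm one and let $0<\eps<1$. Then there are a unitary $a\in A$ and complete contractions $\sigma,\iota:F\to F$, with $\sigma\iota=\id$, such that $Q'(b)=\sigma Q(ab)$ is $\eps$-positive.
\end{claim}

\begin{pf}
Put $\delta=\eps^2/6$. By the Russo--Dye theorem there is a unitary $a$ with $\|Q(a)\|>1-\delta$. Choose $y$ in some $F_m$ with $\|Q(a)-y\|<\delta$, and unit vectors $\xi,\eta\in H_m$ with $\langle y\eta,\xi\rangle=\|y\|$. Identify $F^m$ with $F$ and put $\sigma(z\ot z')=\langle z\eta,\xi\rangle z'$ and $\iota(z')=\xi\eta^*\ot z'$. Then $\|Q'(1)-1\|\le3\delta$. If $\omega$ is a state, write $\omega Q'=\langle\pi(\cdot)\zeta,\zeta'\rangle$ with $\pi$ a unital representation, $\|\zeta\|=1$ and $\|\zeta'\|\le1$. We have $\|\zeta-\zeta'\|^2\le6\delta=\eps^2$, so the vector state of $\zeta$ is as required.
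\end{pf}

The inequality of Pisier \cite{pis} and Haagerup \cite{haa} states that for a contraction $U$ from a C*-algebra to a Hilbert space there are states $f,g$ with $\|Ub\|^2\le f(b^*b)+g(bb^*)$ for all $b$. We need a form of it in which the state is prescribed and the error does not depend on the number of terms. The proof uses Haagerup's device of exponentiating.

\begin{claim}{Lemma 1.4}
Let $U$ be a contraction from a unital C*-algebra $A$ to a Hilbert space, let $\xi$ be a unit vector, and let $\phi$ be a state within distance $\eps>0$ of $\langle U(\cdot),\xi\rangle$. If $b_1,\dots,b_n\in A$ and $b=\sum(b_k^*b_k+b_kb_k^*)$, then
\[
\sum\|Ub_k\|^2\le2\phi(b)+7\sqrt\eps\,\|b\| .
\]
\end{claim}

\begin{pf}
By taking real and imaginary parts and scaling, it is enough to show that $\sum\|Uh_k\|^2\le2\phi(h)+7\sqrt\eps$ when the $h_k$ are self-adjoint and $h=\sum h_k^2\le1$. Let $S=\sum s_kh_k$ with independent random signs $s_k$. Then $\E S^2=h$ and
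\[
\E S^4=h^2+\sum_{k<l}(h_kh_l+h_lh_k)^2\le h^2+2\sum_kh_khh_k\le3 .
\]
For $t>0$ put $c=1-\E\cos tS$ and $r_k=\E\,s_k(tS-\sin tS)$. We have $0\le c\le t^2h/2$ and, by Bessel's inequality,
\[
\sum r_k^2\le\E(tS-\sin tS)^2\le t^4\,\E S^4/4\le3t^4/4 .
\]
The Pisier--Haagerup inequality gives $\sum\|Ur_k\|^2\le3t^4/2$. By symmetry $\E e^{itS}=1-c$ and $\E s_ke^{itS}=i(th_k-r_k)$. Since $\|Ue^{itS}\|\le1$, Bessel's inequality in the Hilbert space yields
\[
\sum\|U(th_k-r_k)\|^2\le1-\|U(1-c)\|^2\le2\big(1-\|U(1-c)\|\big)\le t^2\phi(h)+2\eps .
\]
In the last step we used $\|U(1-c)\|\ge1-\phi(c)-\eps$. Consequently $t^2\sum\|Uh_k\|^2\le2t^2\phi(h)+4\eps+3t^4$. Take $t^2=\sqrt\eps$.
\end{pf}

\begin{claim}{Theorem 1.5}
Let $A$ be a C*-algebra and let $Q:A\to F$ be a surjective operator. Then there are a completely bounded map $j:F\to A$ and an operator $q:F\to F$ with $qQj=\id$.
\end{claim}

\begin{pf}
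Since $A$ is the range of a completely bounded projection on its unitisation, we may assume that $A$ is unital, and also that $\|Q\|=1$. Choose $C\ge1$ so that each contraction in $F$ is the image of an element of norm at most $C$, and put $\eps=(28C^2)^{-2}$. The map $Q'$ of Lemma 1.3 has the same lifting property with the same constant. We may therefore assume that $Q$ is an $\eps$-positive contraction.

Let $Z$ be the set of pairs $(x,\phi)$, with $x\in\Omega$ and $\phi$ a state of $A$, such that $\|\phi-\omega_xQ\|\le\eps$. With the weak* topology on the states, $Z$ is compact and projects onto $\Omega$. Hence there is a Radon probability measure $\nu$ on $Z$ with marginal $\mu$.

Fix $m$ and write $F_m=M_n$. This algebra has a basis of $n^2$ unitaries $u_g$ which are orthogonal for the trace. Lift each of them to an element of norm at most $C$ and extend linearly, to obtain $\rho:M_n\to A$ with $Q\rho=\id$. We have no useful bound for $\|\rho\|$. However, the maps $\Phi_m,\Psi_m:M_n\to A$ defined by
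\[
\Phi_m(e_{st})=\frac1n\sum_i\rho(e_{is})^*\rho(e_{it}),\qquad
\Psi_m(e_{st})=\frac1n\sum_i\rho(e_{is})\rho(e_{it})^*
\]
have positive Choi matrices, and so are completely positive. Changing orthonormal basis from the $e_{is}$ to the $n^{-1/2}u_g$ gives
\[
\Phi_m(1)=n^{-2}\sum_g\rho(u_g)^*\rho(u_g)\le C^2,
\]
and likewise $\Psi_m(1)\le C^2$.

Let $(x,\phi)\in Z$. Let $(\pi_x,\xi_x)$ be the cyclic representation of $\omega_x$ and put $Ub=\pi_x(Qb)\xi_x$. With $\hat x=x_1\ot\dots\ot x_m$ and $f_1,\dots,f_n$ the standard basis of $H_m$, put $b_i=n^{-1/2}\rho(f_i\hat x^*)$. Then
\[
\sum\|Ub_i\|^2=1,\qquad\sum b_i^*b_i=\Phi_m(e_m(x)),\qquad\sum b_ib_i^*=\Psi_m(\gamma e_m(x)).
\]
Since $14\sqrt\eps\,C^2=1/2$, Lemma 1.4 shows that
\[
\phi\big(\Phi_m(e_m(x))\big)+\phi\big(\Psi_m(\gamma e_m(x))\big)\ge1/4 .
\]
Integrate over $Z$. One of the two terms has integral at least $1/8$ for infinitely many $m$. Accordingly let $\alpha$ be $\id$ or $\gamma$, and let $\Theta_m$ be $C^{-2}\Phi_m$ or $C^{-2}\Psi_m$. As $e_k(x)\ge e_m(x)$ for $k\le m$, we obtain, for these $m$,
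\begin{equation}\label{large}
L_k(\Theta_m):=\int_Z\phi\big(\Theta_m(\alpha e_k(x))\big)\,d\nu\ge\frac1{8C^2}\qquad(k\le m).
\end{equation}

Expand $\alpha e_k(x)=\sum f_{st}(x)e_{st}$ in the matrix units of $F_k$, and let $\psi_{st}=\int f_{st}(x)\phi\,d\nu$, a weak* integral in $A^*$. Then $L_k(\Theta)=\sum\psi_{st}(\Theta(e_{st}))$. We use this formula to define $L_k$ for maps into $A^{**}$, and it is continuous for pointwise weak* convergence. Take a cluster point of the maps $\Theta_m$ in (\ref{large}). It extends to a completely positive contraction $\Theta:F\to A^{**}$ with $L_k(\Theta)\ge1/(8C^2)$ for every $k$.

Partition $Z$ into finitely many Borel sets $Z_i$ on which the $f_{st}$ are nearly constant. Put $\psi_i=\int_{Z_i}\phi\,d\nu$, and let $y_i$ be a value of $\alpha e_k(x)$ on $Z_i$. The sums $\sum\psi_i(\Theta'(y_i))$ approximate $L_k(\Theta')$, uniformly over contractions $\Theta':F\to A^{**}$, and $\sum\psi_i$ is the fixed state $\int\phi\,d\nu$. Lemma 1.2, for this state and $\eta=1/(40C^2)$, therefore gives a completely positive contraction $j_0:F\to A$ with $L_k(j_0)\ge1/(10C^2)$ for all $k$. By the definition of $Z$ and bounded convergence,
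\[
\mathrm{Re}\,\lambda(Qj_0\alpha)\ge\frac1{10C^2}-\eps>0 .
\]
By Lemma 1.1 there are completely positive maps $j_1,q_1$ for which $I=q_1Qj_0\alpha j_1$ is invertible. The map $j=j_0(\alpha j_1\alpha)$ is completely positive for either choice of $\alpha$, and $q_1Qj=I\alpha$. Put $q=\alpha I^{-1}q_1$.
\end{pf}

\section{Complemented subspaces}

Write $R$ for the hyperfinite II$_1$ factor, which is the direct summand of $F^{**}$ supporting $\tau$. Write $X\approx Y$ for isomorphism of Banach spaces. An operator {\em preserves a copy} of $Y$ if it is bounded below on a subspace isomorphic to $Y$. We shall prove the following three theorems.

\begin{claim}{Theorem 2.1}
Let $T$ be an operator from a C*-algebra $A$ to a separable Banach space $X$. The following are equivalent.

(i) The identity of $F$ factors through $T$.

(ii) There is an operator $q:X\to F$ such that $qT$ is surjective.

(iii) $T^*$ preserves a copy of $R_*$.

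(iv) $T^*$ preserves a copy of the predual of a von Neumann algebra which is not of Type I.
\end{claim}

\begin{claim}{Theorem 2.2}
Let $X$ be a complemented subspace of a separable nuclear C*-algebra. The following are equivalent.

(i) $X\approx F$.

(ii) $X^*\approx F^*$.

(iii) $F$ is isomorphic to a quotient of $X$.

(iv) $X^*$ contains an isomorphic copy of the predual of a von Neumann algebra which is not of Type I.
\end{claim}

\begin{claim}{Theorem 2.3}
(i) Let $T$ be a completely bounded map from a C*-algebra to a separable nuclear C*-algebra. If the identity of $F$ factors through $T$, then it does so by means of completely bounded maps.

(ii) Let $X$ be a completely complemented subspace of a separable nuclear C*-algebra. If $X$ satisfies one of the conditions of Theorem 2.2, or contains a completely isomorphic copy of $F$, then $X$ is completely isomorphic to $F$.
\end{claim}

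The first step is valid for all Banach spaces.

\begin{claim}{Lemma 2.4}
Let $T:Y\to X$ be an operator, with $X$ separable. If $T^*$ preserves a copy of the predual of a von Neumann algebra $\cm$ which is not of Type I, then there is an operator $q:X\to F$ such that $qT$ is surjective.
\end{claim}

\begin{pf}
Passing to a summand, assume that $\cm$ is nonzero and has no Type I part. There is an operator $J:\cm_*\to X^*$ with $\|T^*Jf\|\ge\|f\|$ for all $f$. Let $W:X\to\cm$ be the restriction of $J^*$, and let $B_Y$ be the unit ball of $Y$. By the Hahn--Banach theorem the weak* closure of $WT(B_Y)$ contains the unit ball of $\cm$. By convexity so does its $\sigma$-strong closure.

Let $(x_i)$ be dense in $X$, and put $p_0=1$ and $N_0=\C1$. We construct nonzero projections $p_0\ge p_1\ge\dots$ and subalgebras $N_k\cong M_{2^k}$ of $\cm$, with unit $p_k$, such that for $k\ge1$:

(a) $p_k$ commutes with $N_{k-1}$, and $p_kN_{k-1}\subseteq N_k$;

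(b) $\mathrm{dist}(p_kW(x_i)p_k,N_k)\le1/k$ for $i\le k$;

(c) each contraction in $N_k$ is within $1/2$ of $p_kWT(y)p_k$ for some $y\in B_Y$.

Write $p=p_{k-1}$. The commutant of $N_{k-1}$ in $p\cm p$ is isomorphic to a corner of $\cm$, so it has no Type I part and contains a unital copy of $M_2$. Hence $p\cm p=N\ot P$, where $N\cong M_{2^k}$ contains $N_{k-1}$ and $P$ is the relative commutant of $N$. Regard the elements of $p\cm p$ as matrices over $P$. Fix a normal state $f$ of $P$, and put $\eta=4^{-k-1}$.

For each $z$ in a finite $1/4$-net of the unit ball of $N$, choose $y_z\in B_Y$ so that $a_z=pWT(y_z)p-z$ is $\sigma$-strongly small. Let $h$ be the sum of $a^*a$ over all entries $a$ of all the $a_z$. We can arrange that $f(h)<\eta^2$. The spectral projection $e\in P$ of $h$ for $[0,\eta^2]$ is then nonzero, and $\|a_ze\|\le1/4$ for each $z$.

Next consider the real and imaginary parts of the entries of $pW(x_i)p$, for $i\le k$. By taking spectral projections of successive compressions, we find a nonzero projection $p_k\le e$ in $P$ which compresses each of these finitely many elements to within any prescribed distance of a scalar multiple of $p_k$. Put $N_k=Np_k$. Then (a), (b) and (c) hold.

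The limit of the algebras $N_{k-1}\to N_k$, under the embeddings $z\mapsto p_kz$, is $F$. Let $\iota_k:N_k\to F$ be the canonical maps. For $x\in X$ it follows from (b) that there are $z_k\in N_k$ with $\eps_k=\|p_kW(x)p_k-z_k\|\to0$. For $l\ge k$,
\[
\|\iota_lz_l-\iota_kz_k\|=\|z_l-p_lz_k\|\le\eps_k+\eps_l .
\]
Thus $q(x)=\lim\iota_kz_k$ exists and is independent of the choices. The map $q$ is linear, with $\|q\|\le\|W\|$. By (c), each contraction in $\iota_k(N_k)$ is within $1/2$ of $qT(B_Y)$. Successive approximation shows that $qT$ is surjective.
\end{pf}

Taking $T$ to be the identity, and recalling that $R_*\subseteq F^*$, we see that a separable Banach space $X$ has $F$ as a quotient if and only if $X^*$ contains a copy of $R_*$.

\begin{pf}[The proof of Theorem 2.1]
Clearly (i) implies (ii) and (iii) implies (iv). If $qT$ is surjective then $T^*q^*$ is bounded below on $F^*$, which contains $R_*$, and so (ii) implies (iii). Lemma 2.4 shows that (iv) implies (ii), and Theorem 1.5 that (ii) implies (i).
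\end{pf}

\begin{pf}[The proof of Theorem 2.2]
Condition (i) implies (ii) and (iii), and each of these implies (iv). Assume (iv), and let $P$ be a projection from the algebra onto $X$. Since $P^*$ is bounded below on $X^*$, Theorem 2.1 shows that $X\approx F\oplus Y$ for some space $Y$.

By Kirchberg's theorem \cite{kir}, the identity of a separable unital nuclear C*-algebra factors through $F$ by unital completely positive maps. So every separable nuclear C*-algebra is completely isomorphic to a completely complemented subspace of $F$. In particular $F\approx X\oplus Z$ for some $Z$. Applied to $c_0(F)$, the same fact gives $F\approx c_0(F)$, as in \cite{ara} and \cite[Lemma 1.2]{pow}. Pe\l czy\'nski's decomposition method now gives
\[
X\approx F\oplus F\oplus Y\approx F\oplus X\approx c_0(X)\oplus c_0(Z)\oplus X\approx c_0(X)\oplus c_0(Z)\approx F .
\]
\end{pf}

\bigskip
\noindent{\bf Complete isomorphism}
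\medskip

\noindent Theorem 1.5 already provides a completely bounded map $j$. It remains to replace the left inverse, and we do this with an adjoint of the kind introduced by Accardi and Cecchini \cite{ac}.

Represent $N=F^{**}$ in standard form \cite{haa2}, with conjugation $\cj$. Each state $\phi$ of $F$ is given by a unique vector $\xi_\phi$ in the self-dual cone, and $\|\xi_\phi-\xi_{\phi'}\|^2\le\|\phi-\phi'\|$. The cone is preserved by $b\cj b\cj$ for each $b\in N$, so the sesquilinear form
\[
s_\phi(b,b')=\langle b\,\cj b'\cj\,\xi_\phi,\xi_\phi\rangle\qquad(b,b'\in N)
\]
is positive semidefinite. Since $\cj N\cj=N'$, every functional $\psi$ with $0\le\psi\le\phi$ has the form $s_\phi(\cdot,m)$ with $0\le m\le1$.

\begin{claim}{Lemma 2.5}
If $V:F\to F$ is completely bounded and has a bounded left inverse, then the identity of $F$ factors through $V$ by means of completely bounded maps.
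\end{claim}

\begin{pf}
After scaling we have $QV=\id$ with $\|Q\|=1$. Put $C=\|V\|$, and let $\eps>0$ be small in terms of $C$. In the notation of Lemma 1.3, replace $Q$ by $Q'$ and $V$ by $a^*V(\iota(\cdot))$. We may thus assume that $Q$ is an $\eps$-positive contraction, $QV=\id$ and $\|V\|\le C$. Maps defined on $F$ will be extended normally to $N$ without change of notation. Throughout, $u$ denotes an arbitrary self-adjoint unitary in $F$.

Choose a state $\phi$ within $\eps$ of $\tau Q$. Write $u=p_+-p_-$ with complementary projections $p_\pm$. There are positive functionals $\psi_\pm$, of norm $\tau(p_\pm)$, within $\eps\tau(p_\pm)$ of $\tau(p_\pm Q(\cdot))$. The state $\phi'=\psi_++\psi_-$ is within $2\eps$ of $\phi$, and $\psi_+-\psi_-=s_{\phi'}(\cdot,m)$ for a contraction $m$. Hence for $b\in N$ with $\|b\|\le C$,
\[
|\tau(uQb)|\le\eps C+s_{\phi'}(b,b)^{1/2}\le\eps C+\big(s_\phi(b,b)+2C^2\sqrt{2\eps}\,\big)^{1/2}.
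\]
We take $\eps$ so small that, for such $b$,
\begin{equation}\label{polar}
|\tau(uQb)|\ge1/2\quad\mbox{implies}\quad s_\phi(b,b)\ge1/8 .
\end{equation}

As $N$ is injective, Wittstock's theorem \cite{wit} gives $V=\sum_{l=1}^4\theta_lV_l$ with $|\theta_l|=1$ and $V_l:F\to N$ completely positive. Put $\chi=\sum\phi V_l$. The restriction of $\chi$ to the summand $R$ has a density with respect to $\tau$. A spectral projection $c\in R$ of this density satisfies, for some constant $K$,
\[
\tau(c)\ge3/4,\qquad\chi(cyc)\le K\tau(y)\quad(y\ge0).
\]
Now $\tau(uQV(cuc))=\tau(ucuc)\ge2\tau(c)-1\ge1/2$. By (\ref{polar}),
\[
s_\phi(V(cuc),V(cuc))\ge1/8\quad\mbox{for every }u .
\]

For $\|b'\|\le C$, the functional $y\mapsto s_\phi(Vy,b')$ is a combination, with unimodular coefficients, of sixteen positive functionals dominated by $C\chi$. If $\psi$ is one of these and $0\le d\le1$, then
\[
|\psi(dud-cuc)|\le2C\|\chi\|^{1/2}\chi((d-c)^2)^{1/2}.
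\]
By Kaplansky's theorem we can therefore choose a positive contraction $d\in F$ such that
\begin{equation}\label{pair}
\mathrm{Re}\,s_\phi(V(dud),V(cuc))\ge1/9\quad\mbox{for every }u .
\end{equation}

For positive $b\in F$ the functional $y\mapsto s_\phi(b,V_l(cy^*c))$ is positive and dominated by $K\|b\|\tau$. Thus there are linear maps $W_l:F\to R$ with
\[
\tau(W_l(b)y^*)=s_\phi(b,V_l(cyc))\qquad(b,y\in F).
\]
They are completely positive. Indeed, given $b_i,y_i\in F$, factor the positive matrix $[V_l(cy_iy_j^*c)]$ as $[\sum_kx_{ki}^*x_{kj}]$. Then
\[
\sum_{i,j}\tau\big(y_i^*W_l(b_i^*b_j)y_j\big)=\sum_k\Big\|\sum_jb_j\,\cj x_{kj}\cj\,\xi_\phi\Big\|^2\ge0 .
\]
With $W=\sum\bar\theta_lW_l$, the inequality (\ref{pair}) reads $\mathrm{Re}\,\tau(uWV(dud))\ge1/9$.

Apply Lemma 1.2, for the algebra $F$ and the state $\tau$, to a contractive multiple of each $W_l$. Testing with the two functionals $\tau(p_\pm\,\cdot)$, we obtain a completely bounded map $W':F\to F$ such that the operator $S(y)=W'V(dyd)$ satisfies
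\[
\mathrm{Re}\,\tau(uS(u))\ge1/10\quad\mbox{for every }u .
\]
Choose independent uniformly distributed orthonormal bases of $\C^{n_1},\dots,\C^{n_k}$. Let $u\in F_k$ be diagonal in the product basis, with independent random signs as entries. Averaging $\omega_x$ over the coordinates after the $k$th gives the state $\tau(e_k(x)\,\cdot)/\tau(e_k(x))$, and so
\[
\E\,\tau(uS(u))=\int\omega_x(S(e_k(x)))\,d\mu(x).
\]
Letting $k\to\infty$ we find that $\mathrm{Re}\,\lambda(S)\ge1/10$. Lemma 1.1 completes the proof.
\end{pf}

\begin{pf}[The proof of Theorem 2.3]
(i) Let $T:A\to B$ be as in the statement. By Theorem 1.5, applied to a surjection $qT$, there is a completely bounded map $j:F\to A$ such that $Tj$ has a bounded left inverse. By Kirchberg's theorem there is a completely bounded map $\beta:B\to F$ with a completely bounded left inverse. Apply Lemma 2.5 to $V=\beta Tj$.

(ii) Suppose first that $X$ contains a completely isomorphic copy of $F$. Since $R$ is injective, the isomorphism of this copy onto $F\subseteq R$ extends to an operator $X\to R$. By Kaplansky's theorem its adjoint is bounded below on $R_*$. So in every case Theorem 2.2 gives $X\approx F$, and the identity of $F$ factors through the completely bounded projection onto $X$. By (i), $X$ contains a completely complemented complete copy of $F$. All the isomorphisms in the decomposition argument for Theorem 2.2 can now be taken to be complete isomorphisms.
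\end{pf}

\medskip
\noindent{\bf Remark 2.6.}\ The two conditions which suffice in the commutative theory cannot be added to Theorem 2.2. If $K$ is a Cantor space then $C(K)$ has nonseparable dual and contains an isometric copy of $F$. It is not isomorphic to $F$, since it has the Dunford--Pettis property while $F$ contains a complemented copy of $\ell^2$. In Theorem 2.1 the domain cannot be an arbitrary Banach space, as a quotient map $\ell^1\to F$ shows. Nor can the separability of $X$ be dropped: the adjoint of the identity of $R$ preserves $R_*$, but $R$ is a Grothendieck space \cite{pfi} and so has no complemented copy of $F$. Our results do not classify the complemented subspaces of $F$ which fail the conditions of Theorem 2.2, and we do not know whether nuclearity is needed in Theorem 2.3\,(i).

\end{document}
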